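\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\kk}{\Bbbk}
\newcommand{\ve}{\varepsilon}
\newcommand{\cj}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Multidimensional rational function progressions]{On the multidimensional Szemer\'edi theorem for rational functions in finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R_1,\dots,R_k\in\Z[y,y^{-1}]$ be linearly independent modulo constants, and let $v_1,\dots,v_k\in\Z^D$ be nonzero. We show that, in large characteristic, every dense subset of $\F_q^D$ contains the expected number of configurations $x,x+R_1(y)v_1,\dots,x+R_k(y)v_k$. The same holds for vector-valued rational functions whose poles are defined over $\F_q$ and satisfy a separation condition.
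\end{abstract}

\maketitle

\section{Introduction}
Given rational functions $R_1,\dots,R_k\in\Q(y)$ and nonzero vectors $v_1,\dots,v_k\in\Z^D$, write $\mathrm{ex}(\F_q^D)$ for the maximum size of a set $A\subset\F_q^D$ in which no $k+1$ distinct points have the form
\begin{equation}\label{pattern}
x,\ x+R_1(y)v_1,\ \dots,\ x+R_k(y)v_k.
\end{equation}
If the $R_i$ are distinct integer polynomials vanishing at $0$, then $\mathrm{ex}(\F_p^D)=o(p^D)$ by the theorem of Bergelson and Leibman~\cite{BL}. For rational functions there is no corresponding theorem in the integers to appeal to, and even a qualitative bound has to be proved in the finite field itself.

Assume from now on that $1,R_1,\dots,R_k$ are linearly independent. For polynomials, the configurations~\eqref{pattern} can then be counted. Following work of Bourgain and Chang~\cite{BC} on $x,x+y,x+y^2$, this was done by Peluse~\cite{P} when $D=1$, by Han, Lacey, and Yang~\cite{HLY} for planar corners of distinct degrees, and by Kuca~\cite{K} in general. Kuca showed that
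\begin{equation}\label{count}
\E_{x,y}f_0(x)\prod_{i=1}^kf_i(x+R_i(y)v_i)=\E_xf_0(x)\prod_{i=1}^k\E_{n\in\F_p}f_i(x+nv_i)+O(p^{-\gamma})
\end{equation}
for some $\gamma>0$ and all functions $f_i$ on $\F_p^D$ bounded by $1$. He and Shao~\cite{HS} have recently treated vector-valued polynomials.

Bourgain and Chang also counted the progressions $x,x+y,x+1/y$, and asked about other rational functions. Hong and Lim~\cite{HL} proved~\eqref{count} for rational functions when $k=2$ and $D=1$, and Lim~\cite{Li} did so for corners, where $k=D=2$. For larger $k$, Hong~\cite{H} handled the case $R_i=P_i\circ\varphi$, with polynomials $P_i$ and a single rational function $\varphi$. He pointed out that the available methods for more general rational functions stop at three points. The difficulty is that differencing does not simplify a rational function, so PET induction does not terminate. For example, none of these results shows that a dense subset of $\F_p^3$ contains a corner
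\[
(x_1,x_2,x_3),\ (x_1+y,x_2,x_3),\ (x_1,x_2+y^2,x_3),\ (x_1,x_2,x_3+1/y).
\]

We settle the qualitative problem for Laurent polynomials, for every length and in every dimension.

\begin{theorem}\label{laurent}
Let $R_1,\dots,R_k\in\Z[y,y^{-1}]$ be such that $1,R_1,\dots,R_k$ are linearly independent, let $v_1,\dots,v_k\in\Z^D$ be nonzero, and let $\ve>0$. If the characteristic of $\F_q$ is large enough, then every $A\subset\F_q^D$ of density $\alpha$ contains the configuration~\eqref{pattern} for at least
\[
(\alpha^{k+1}-\ve)q^{D+1}
\]
pairs $(x,y)\in\F_q^D\times\F_q^\times$. In particular, $\mathrm{ex}(\F_p^D)=o(p^D)$.
\end{theorem}

This follows from an asymptotic formula in which the shifts may have many poles and need not move along lines. For $r\in\F_q(y)^D$, the \textit{degree} of $r$ is the largest degree of a coordinate, and a \textit{pole} of $r$ is a pole of some coordinate. We call $r$ \textit{split} if all of its poles lie in $\F_q\cup\{\infty\}$. We call $r_1,\dots,r_k\in\F_q(y)^D$
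\begin{itemize}
\item \textit{independent} if, for linear forms $\lambda_1,\dots,\lambda_k$ on $\F_q^D$, the function $\sum_i\lambda_i(r_i)$ is constant only when every $\lambda_i(r_i)$ is zero;
\item \textit{separated} if, for every linear form $\lambda$ and every nonempty set $I$ of indices $i$ with $\lambda(r_i)\neq0$, there exist $i\in I$ and a pole of $\lambda(r_i)$ that is also a pole of $\lambda(r_i-r_j)$ for all $j\in I\setminus\{i\}$.
\end{itemize}
Let $V_i$ be the smallest subspace of $\F_q^D$ with $r_i\in V_i\otimes\F_q(y)$.

\begin{theorem}\label{main}
For all $k,d,D\in\N$ and $\ve>0$ there exists $c>0$ with the following property. Let $\F_q$ have characteristic at least $c$, and let $r_1,\dots,r_k\in\F_q(y)^D$ be split, independent, separated, and of degree at most $d$. Then
\[
\Big|\E_{x,y}f_0(x)\prod_{i=1}^kf_i(x+r_i(y))-\E_xf_0(x)\prod_{i=1}^k\E_{v\in V_i}f_i(x+v)\Big|\leq\ve
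\]
for all $f_0,\dots,f_k:\F_q^D\to\C$ bounded by $1$.
\end{theorem}

Separation often follows from independence; see Lemma~\ref{examples}. For instance, the theorem applies to $r_i=v_i/(y+i)$, and to $r_i=R_iv_i$ whenever the $R_i$ are split and have poles of distinct orders at $\infty$. Unlike~\eqref{count}, our error term comes with no rate. Families that are not split or not separated are not covered by our argument.

The proof has two parts. The first shows that the average is controlled by some box norm. There is an algebraic obstacle to this. If $\zeta\in\F_\ell$ has order $p$ and $f_i(x)=\exp(2\pi\sqrt{-1}\,c_i\zeta^{\lambda(x)}/\ell)$ on $\F_p^D$, then $\prod_if_i(x+r_i(y))=1$ whenever $\sum_ic_i\zeta^{\lambda(r_i(y))}=0$. These are analogues of Ledrappier's example~\cite{Le}. We use the method of OpenAI's solution of Rokhlin's multiple mixing problem~\cite{O} to show that any failure of control produces exact relations, and we prove that these relations generate a module over a commutative ring. We then substitute for $y$ a large family of fractional linear functions, chosen so that few distinct poles occur, and reach a contradiction by counting transcendence degrees.

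This gives no information on the order or the directions of the box norm. The second part of the proof replaces the directions, one at a time, by the subspace $V_i$, and then reduces the order to one. It uses the degree lowering method of Peluse~\cite{P}, in the form given to it by Peluse and Prendiville~\cite{PP}. The use of eigenfunctions, and the idea of exchanging the directions of a box norm, come from Kuca~\cite{K} and Frantzikinakis and Kuca~\cite{FK}.

Section~\ref{prelims} contains notation and the statements of the two parts, Theorems~\ref{twisted} and~\ref{control}. Degree lowering is carried out in Section~\ref{lowering}. In Section~\ref{limit} we reduce box norm control to Proposition~\ref{abstract}, a statement about random measures, which is proved in Sections~\ref{grids} and~\ref{final}.

\section{Preliminaries}\label{prelims}
\subsection{Definitions and notation}
Set $V:=\F_q^D$ and fix a nontrivial additive character $\psi$ of $\F_q$. A function is \textit{$1$-bounded} if its modulus is at most $1$, and $\cj$ denotes complex conjugation. Rational functions are given the value $0$ where they are undefined. The notation $o(1)$ refers to the limit of large characteristic with $k,d,D$ fixed, and is uniform in everything else.

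For a subspace $H$, put $\E(f|H)(x):=\E_{h\in H}f(x+h)$. Put $\Delta_hf(x):=f(x+h)\overline{f(x)}$ and $\Delta_{h_1,\dots,h_s}:=\Delta_{h_1}\cdots\Delta_{h_s}$. The \textit{box norm} along subspaces $H_1,\dots,H_s$ is given by
\[
\|f\|_{H_1,\dots,H_s}^{2^s}:=\E_x\E_{h_1\in H_1,\dots,h_s\in H_s}\Delta_{h_1,\dots,h_s}f(x).
\]
A vector in the subscript stands for the line that it spans. The norm is symmetric in the $H_j$, does not decrease when a subspace is added to the list, and satisfies $\|f\|_H=\|\E(f|H)\|_{L^2}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{box}
|\E_xf(x)g_1(x)\cdots g_s(x)|\leq\|f\|_{H_1,\dots,H_s}
\end{equation}
whenever each $g_j$ is $1$-bounded and $H_j$-invariant.

The Weil bound (see~\cite{Bo}) states that $\E_y\psi(R(y))=O_{\deg R}(q^{-1/2})$ for every nonconstant $R\in\F_q(y)$ of degree less than the characteristic. With Parseval's identity it gives, for $1$-bounded $f,g$ and $r$ of bounded degree,
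\begin{equation}\label{two}
\E_{x,y}g(x)f(x+r(y))=\E_{x,y}\E(g|H)(x)\E(f|H)(x+r(y))+o(1),
\end{equation}
where $H$ is the common kernel of the linear forms $\lambda$ for which $\lambda(r)$ is constant.

\begin{lemma}\label{examples}
An independent family $r_1,\dots,r_k$ is separated in each of the following cases:
\begin{enumerate}
\item the $r_i$ have at most two poles altogether;
\item each $r_i$ has only one pole;
\item $r_i=R_iv_i$, and each $R_i$ has a pole at which its order exceeds those of $R_1,\dots,R_{i-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the second case any $i\in I$ works, and in the third the largest one does. In the first, let the poles be among $b,b'$. View each of the functions $0$ and $\lambda(r_i)$, $i\in I$, as an edge of a bipartite graph, joining its polar part at $b$ to its polar part at $b'$. The alternating sum around a cycle would be constant, so the graph is a forest. It has at least two edges, and hence at least two edges that end in a leaf. One of them is the required $\lambda(r_i)$.
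\end{proof}

Theorem~\ref{laurent} follows from Theorem~\ref{main} and the first case of the lemma. Indeed, put $g_i:=\E(1_A|V_i)$. Then $\E\,1_A/g_i\leq1$, so H\"older's inequality gives
\[
\alpha^{k+1}\leq\E(1_Ag_1\cdots g_k)\prod_{i=1}^k\E(1_A/g_i)\leq\E(1_Ag_1\cdots g_k).
\]

\subsection{Counting progressions}
The induction requires twisted averages. Let $I\subset\{1,\dots,k\}$, and for each $i\notin I$ and $x\in V$ let $\xi_{i,x}$ be a linear form on $V_i$, depending arbitrarily on $x$. Define
\[
\Lambda:=\E_{x,y}f_0(x)\,\psi\Big(\sum_{i\notin I}\xi_{i,x}(r_i(y))\Big)\prod_{i\in I}f_i(x+r_i(y)).
\]
Write $1_{\xi=0}$ for the indicator function of the set of $x$ at which all of the $\xi_{i,x}$ vanish. Theorem~\ref{main} is the case $I=\{1,\dots,k\}$ of the next result.

\begin{theorem}\label{twisted}
If $r_1,\dots,r_k$ are as in Theorem~\ref{main} and the $f_i$ are $1$-bounded, then
\[
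\Lambda=\E_xf_0(x)1_{\xi=0}(x)\prod_{i\in I}\E(f_i|V_i)(x)+o(1).
\]
\end{theorem}

Call a finite family in $\F_q(y)^D$ \textit{triangular} if every subfamily with at least two members has a member $r$ such that the differences between $r$ and the other members of the subfamily have a common pole. The following statement takes the place of PET induction. It does not assume independence.

\begin{theorem}\label{control}
For all $k,d,D\in\N$ and $\delta>0$ there exist $s\in\N$ and $c,\ve>0$ with the following property. Let $\F_q$ have characteristic at least $c$, and let $r_0,\dots,r_k\in\F_q(y)^D$ be split, triangular, and of degree at most $d$. Let $Z$ be a finite set, and let $f_{i,z}:V\to\C$ be $1$-bounded with
\[
\E_{z\in Z}\Big|\E_{x,y}\prod_{i=0}^kf_{i,z}(x+r_i(y))\Big|\geq\delta.
\]
Then for each $i$ there are nonzero $w_1,\dots,w_s\in V$ such that $\E_{z}\|f_{i,z}\|_{w_1,\dots,w_s}\geq\ve$.
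\end{theorem}

Its proof uses the polynomial case, which is the PET induction of~\cite{BL}. We include the argument in the form that we need.

\begin{lemma}\label{pet}
Let $n\geq1$, and let $p_0,\dots,p_n\in\F_q[y]^D$ have degree at most $d$, where $d$ is less than the characteristic. Suppose that $p_j-p_0$ is nonconstant for all $j\geq1$. Then there is a probability distribution on $s$-tuples $w$ of nonzero vectors such that
\[
\Big|\E_{x,y}\prod_{j=0}^nf_j(x+p_j(y))\Big|^C\leq\E_w\|f_0\|_{w_1,\dots,w_s}+C/q
\]
for all $1$-bounded $f_j$. Here $s$ and $C$ depend only on $n$ and $d$.
\end{lemma}
\begin{proof}
Let $e:=\max_j\deg(p_j-p_0)$. If $e=1$, let $w_j$ be the leading coefficient of $p_j-p_0$, translate $x$ by $-p_0(y)$, and apply~\eqref{box} on $V\times\F_q$ along the vectors $(-w_j,1)$.

Suppose that $\deg(p_l-p_0)=e\geq2$. Translate $x$ by $-p_l(y)$, apply Cauchy--Schwarz in $x$, and translate back. This bounds the square of the average by the mean, over $h\in\F_q$, of similar averages. In these, each $p_j$ with $p_j-p_l$ constant is deleted, and every other $p_j$ has two children $p_j$ and $p_j+\partial_h(p_j-p_l)$, where $\partial_hp(y):=p(y+h)-p(y)$. Call this \textit{removing} $p_l$. For all but $O(1)$ values of $h$, the first child of $p_0$ differs from every other child by a nonconstant polynomial. For the children of $p_j$, $j\neq0$, this is because it holds at $h=0$, and for the second child of $p_0$ it is because $e\geq2$.

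If the differences within a subfamily have degree at most $e'$, then all of its descendants can be deleted by boundedly many removals of descendants. For $e'=0$, one removal suffices. For $e'>0$, split the subfamily into classes within which differences have degree less than $e'$. Removing a descendant of the subfamily keeps the descendants of each class in that class, so by induction the classes can be deleted in turn. Split the whole family in the same way with $e'=e$, and delete every class except that of $p_0$. This lowers $e$, and the lemma follows by induction.
\end{proof}

\section{The inductive step and the proof of Theorem~\ref{twisted}}\label{lowering}
In this section we assume Theorem~\ref{control}. We work along a sequence of data whose characteristic tends to infinity, pass to subsequences freely, and write $X\gg1$ when $X$ is bounded away from $0$.

For $i\in I$, let $W_i$ be a subspace under which $f_i$ is invariant. We induct on the \textit{type} $(|I|,\sum_{i\in I}\operatorname{codim}W_i)$, ordered lexicographically. The case $I=\emptyset$ follows from independence and the Weil bound, applied for each $x$. So let $I\neq\emptyset$, and assume the theorem for all smaller types.

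Call $g$ a \textit{$V_i$-eigenfunction} if $g(x+v)=g(x)\psi(\xi_x(v))$ for all $x\in V$ and $v\in V_i$, where the $\xi_x$ are linear forms on $V_i$. In that case $\E(g|V_i)(x)=g(x)1_{\xi_x=0}$. If $f_i$ is such a function, then $i$ can be moved out of $I$, and the theorem holds by induction. In particular, we may assume that $V_i\not\subset W_i$ for all $i\in I$. Fix $a\in I$ for which $\dim W_a$ is least.

\begin{lemma}\label{outside}
If $|\Lambda|\gg1$, then $\|f_a\|_{w_1,\dots,w_s}\gg1$ for some bounded $s$ and some $w_1,\dots,w_s\notin W_a$.
\end{lemma}
\begin{proof}
After a fractional linear change of $y$, we may assume that $\infty$ is not a pole of any $r_i$. Let $b_1,\dots,b_J$ list the poles, each one $d+1$ times. For $\eta\in\F_q$, $h\in\F_q^J$, and $\omega\in\{0,1\}^J$, put
\[
\eta_\omega:=\eta+\sum_j\omega_jh_j,\qquad y_\omega:=\Big(y+\sum_j\omega_jh_jb_j\Big)\Big/\eta_\omega.
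\]
The function $r_i(y/\eta)$ is a sum, over the poles $b$, of polynomials of degree at most $d$ in $\eta/(y-b\eta)$. Such a term is killed by $d+1$ differences in the direction $(b,1)$. Hence $\sum_\omega(-1)^{|\omega|}r_i(y_\omega)=0$ as a rational function. Replace $y$ by $y/\eta$ in $\Lambda$, and for each $x$ apply~\eqref{box} in the variables $(y,\eta)$ along the vectors $(b_j,1)$. The twist cancels, and we obtain
\[
\E_{\eta,h}\E_{x,y}\prod_{i\in I}\prod_\omega\cj^{|\omega|}f_i(x+r_i(y_\omega))\gg1.
\]

Let $I':=\{i\in I:W_i=W_a\}$. For $i\in I\setminus I'$ there is a vector $u_i\in W_i\setminus W_a$, by the choice of $a$. Applying~\eqref{box} in $x$ along these vectors, if there are any, gives
\[
\E_{\eta,h}\E_z\E_{x,y}\prod_{i\in I'}\prod_\omega\cj^{|\omega|}\Delta_zf_i(x+r_i(y_\omega))\gg1,
\]
where $z$ ranges over $\prod_i\F_qu_i$. All of the functions here are defined on $V/W_a$.

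We claim that the functions $y\mapsto r_i(y_\omega)$, for $i\in I'$ and $\omega\in\{0,1\}^J$, form a triangular family modulo $W_a$ for all but a proportion $o(1)$ of the $(\eta,h)$. Choose a linear form $\lambda$ that vanishes on $W_a$ but on no $V_i$ with $i\in I'$. A pole of $\lambda(r_i)$ of order $e$ and leading coefficient $c$ becomes a pole of $\lambda(r_i(y_\omega))$ with leading coefficient $c\eta_\omega^e$. The $\eta_\omega$ are pairwise nonproportional linear forms in $(\eta,h)$. So, for almost all $(\eta,h)$, two of the functions $\lambda(r_i(y_\omega))$ with different $\omega$ never have the same nonzero polar part. Given a subfamily, pick any $\omega$ that occurs in it, and apply separation to the members with that $\omega$. This proves the claim.

Fix such a pair $(\eta,h)$ for which the last average is $\gg1$, and apply Theorem~\ref{control} in $V/W_a$. We get $\E_z\|\Delta_zf_a\|_{w_1,\dots,w_s}\gg1$ with all $w_j\notin W_a$. Adding the $u_i$ to this list completes the proof.
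\end{proof}

Let $F_y(x)$ be the product of all factors of $\Lambda$ other than $f_a$, evaluated at the point $(x-r_a(y),y)$. The dual function
\[
F(x):=\E_y\E_{w\in W_a}F_y(x+w)
\]
is $1$-bounded and $W_a$-invariant, and $\Lambda=\E_xf_a(x)F(x)$.

\begin{lemma}\label{lower}
Fix $m\geq0$, and let $H_1,\dots,H_m$ be subspaces. Suppose that either
\begin{enumerate}
\item $\|F\|_{H_1,\dots,H_m,w}\gg1$ for some $w\notin W_a$, or
\item $\|F\|_{H_1,\dots,H_m,V_a,V_a}\gg1$.
\end{enumerate}
Then $\|F\|_{H_1,\dots,H_m,V_a}\gg1$.
\end{lemma}
\begin{proof}
Let $h$ range over $H:=H_1\times\dots\times H_m$, and put $|h|:=h_1+\dots+h_m$. In the first case, let $u_h:=\E(\overline{\Delta_hF}\,|\,\F_qw)$. In the second, let $u_h$ be, on each coset of $V_a$, a largest term of the Fourier expansion of $\overline{\Delta_hF}$. In both cases $u_h$ is $1$-bounded and $\E_{x,h}u_h(x)\Delta_hF(x)\gg1$.

Every factor of $\Delta_hF(x)$ except $F(x+|h|)$ omits some $h_j$. Expand this one factor using the definition of $F$, and apply~\eqref{box} in $h$ with all other variables fixed. Writing $h^\omega:=(h_1^{\omega_1},\dots,h_m^{\omega_m})$ and $U:=\prod_\omega\cj^{|\omega|}u_{h^\omega}$, we get
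\[
\E_{h^0,h^1\in H}\E_{w'\in W_a}\Big|\E_{x,y}U(x-w')\prod_\omega\cj^{|\omega|}F_y(x+|h^\omega|)\Big|\gg1.
\]
After $x$ is translated by $r_a(y)$, the inner average has the same form as $\Lambda$. It has a translate of $U$ in place of $f_a$, and a $W_i$-invariant function in place of each other $f_i$, $i\in I$. In the first case $U$ is invariant under $W_a+\F_qw$, and in the second it is a $V_a$-eigenfunction. So the inductive hypothesis bounds the inner average by $\|U\|_{V_a}+o(1)$, and
\[
\E_{h^0,h^1}\|U\|_{V_a}^2\gg1.
\]

Now $\|U\|_{V_a}^2=\E_\rho\E_xU(x)\overline{U(\rho(x))}$, where $\rho$ chooses a random representative from each coset of $V_a$. Fixing $\rho$ and $h^1$, and writing $h$ for $h^0$, we find that
\[
|\E_{x,h}u_h(x)g(x,h)|\gg1,\qquad g=g_0g_1\cdots g_m.
\]
Here the $g_j$ are $1$-bounded, $g_0$ is $V_a$-invariant in $x$, and $g_j$ does not depend on $h_j$ when $j\geq1$.

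We can replace $u_h$ by $\overline{\Delta_hF}$ while keeping these properties of $g$. In the first case, $u_h$ is an average of translates of $\overline{\Delta_hF}$, and we translate $g$. In the second, $g(\cdot,h)$ is a $V_a$-eigenfunction. On each coset of $V_a$, the mean of $u_hg$ is therefore either $0$ or the mean of $\overline{\Delta_hF}g$, and we set $g_0$ to be $0$ on the cosets of the former kind.

Finally, absorb all factors of $\Delta_hF$ other than $F(x+|h|)$ into $g_1,\dots,g_m$, and apply~\eqref{box} on $V\times H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{twisted}]
Suppose first that
\begin{equation}\label{vanish}
f_0\,1_{\xi=0}\prod_{i\in I\setminus\{a\}}\E(f_i|V_i)=0,
\end{equation}
and that $|\Lambda|\gg1$. Replacing $f_a$ by $\overline F$ turns $\Lambda$ into $\|F\|_{L^2}^2\gg1$. By Lemma~\ref{outside}, we have $\|F\|_{w_1,\dots,w_s}\gg1$ with all $w_j\notin W_a$. We use the first case of Lemma~\ref{lower} $s$ times and the second case $s-1$ times, and get $\|F\|_{V_a}\gg1$. But $\|F\|_{V_a}^2$ is the value of $\Lambda$ when $f_a$ is the $V_a$-invariant function $\E(\overline F|V_a)$, so it is $o(1)$ by induction and~\eqref{vanish}. This contradiction proves the theorem when~\eqref{vanish} holds.

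In general, split $f_0$ into $f_01_{\xi=0}$ and a remainder, and split each $f_i$ with $i\in I\setminus\{a\}$ into $\E(f_i|V_i)$ and a remainder. All but one of the resulting terms satisfy~\eqref{vanish}. The last has the form $\E_{x,y}g(x)f_a(x+r_a(y))$, and~\eqref{two} shows that it gives the main term.
\end{proof}

\section{Proof of Theorem~\ref{control}}\label{limit}
Let $\kk$ be a countable field of characteristic zero, and put $K:=\kk(t_1,t_2,\dots)$ and $\Gamma:=K^D$. Elements of $\Gamma$ are called \textit{sites}. Let $\pi$ be the embedding $t_n\mapsto t_{n+1}$ of $K$ into itself. Let $\Sigma$ be the countable monoid generated by $\pi$ and the $\kk$-automorphisms of $K$ that fix all but finitely many $t_n$. An \textit{affine map} of $\Gamma$ is a map $\kappa\mapsto\sigma\kappa+\kappa_0$ with $\sigma\in\Sigma$.

Let $\mathcal X$ be a compact metrizable space. We write $X_\kappa$ for the coordinates on $\mathcal X^\Gamma$, and $X_W:=(X_\kappa)_{\kappa\in W}$. For a probability measure $\nu$ on $\mathcal X^\Gamma$ and an affine map $\phi$, let $\phi^*\nu$ be the law of $(X_{\phi\kappa})_\kappa$. A \textit{process} is a random probability measure $\nu$ such that $\phi^*\nu$ has the same distribution as $\nu$ for every affine $\phi$. A finite family of sites $\gamma_j\in\kk(t_1,\dots,t_m)^D$ is \textit{$m$-free} if, almost surely, the variables $X_{\gamma_j+\pi^m\Gamma}$ are independent under $\nu$. Finally, put
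\[
\Pi:=\big(t_4\,\kk(t_1,t_2,t_3)[t_4]\big)^D.
\]

\begin{proposition}\label{abstract}
Let $k\geq2$ and $r_0=0$. Let $r_1,\dots,r_k\in\kk(y)^D$ be distinct, have all of their poles in $\kk\cup\{\infty\}$, and each have a pole at $\infty$. Let $\nu$ be a process for which
\begin{enumerate}
\item[(i)] every proper subfamily of $r_0(t_1),\dots,r_k(t_1)$ is $1$-free, and
\item[(ii)] every finite subset of $\Pi$ is $4$-free.
\end{enumerate}
Then, almost surely, $X_{r_0(t_1)},\dots,X_{r_k(t_1)}$ are independent under $\nu$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{control}]
We induct on $k$. The case $k=1$ follows from~\eqref{two}, since there $H\neq0$ and $\|f\|_H\leq\|f\|_w$ for $w\in H$.

Suppose that the theorem fails for some $k\geq2$. Then for each $n$ there are data, over a field $\F_{q_n}$ of characteristic at least $n$, that satisfy the hypothesis but violate the conclusion with $s=n$ and $\ve=1/n$. We reorder the $r_i$, subtract $r_0$ from all of them, and make a fractional linear change of $y$. By triangularity, we can arrange in this way that $r_0=0$ and that $\infty$ is a pole of $r_1,\dots,r_k$.

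All limits below are along a fixed nonprincipal ultrafilter. The $r_i$ define rational functions over the ultraproduct of the $\F_{q_n}$. Let $\kk$ be the subfield generated by their coefficients and finite poles.

Let $\mathcal A_N$ be the algebra of bounded sequences of functions $F_n(x,z,t)$ on $\F_{q_n}^D\times Z_n\times\F_{q_n}^N$, modulo those with $\lim\E|F_n|^2=0$. This is $L^\infty$ of a Loeb probability space, and we view $\mathcal A:=\bigcup_N\mathcal A_N$ as an algebra of random variables. A site $\kappa$ acts on $\mathcal A$ by $\tau_\kappa F(x,z,t):=F(x+\kappa(t),z,t)$, and $\Sigma$ acts by substitution in $t$. These actions preserve expectations, because a birational map of bounded degree is a bijection outside a proportion $O(1/q_n)$ of points. Also $\sigma\tau_\kappa=\tau_{\sigma\kappa}\sigma$.

In what follows, $w_1,\dots,w_s$ denote sequences of nonzero vectors, which do not depend on $z$ or $t$. Call $F$ \textit{uniform} if $\lim\E_{z,t}\|F_n(\cdot,z,t)\|_{w_1,\dots,w_s}=0$ for all $s$ and all $w_1,\dots,w_s$. As in~\cite{HK}, consider the dual functions
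\[
\E_{h\in\F_{q_n}^s}\prod_{0\neq\omega\in\{0,1\}^s}F_\omega\Big(x+\sum_j\omega_jh_jw_j,z,t\Big),\qquad F_\omega\in\mathcal A.
\]
They are closed under conjugation, and also under products, as one sees by concatenating the lists of directions and placing $1$ at the new vertices. By the Gowers--Cauchy--Schwarz inequality, a uniform function is orthogonal to all dual functions. Conversely, $F\in\mathcal A_N$ is uniform if it is orthogonal to the dual functions in $\mathcal A_N$.

Let $\mathbf E$ be the conditional expectation on the $\sigma$-algebra generated by the dual functions. It follows that $\mathbf E$ preserves each $\mathcal A_N$, and that its kernel consists of the uniform functions. The $\tau_\kappa$ and the elements of $\Sigma$ preserve both dual functions and uniform functions, so they commute with $\mathbf E$.

Let $(\gamma_j)$ be a family as in (i) or (ii), with $m=1$ or $m=4$ respectively, and let $F_j\in\pi^m\mathcal A$. We claim that $\prod_j\tau_{\gamma_j}F_j$ is uniform if some $F_l$ is. We may assume that there are at least two factors. If the product is not uniform, then
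\[
\lim\E_{z,t,h}\E_x\prod_j\Delta_hF_j(x+\gamma_j(t),z,t)>0,
\]
where $h$ ranges over a product of lines. Regard $h$ and $t_{m+1},t_{m+2},\dots$ as part of $z$. In case (i), apply the inductive hypothesis with $y=t_1$. In case (ii), fix $t_1,t_2,t_3$ so that the $\gamma_j$ remain defined and distinct and the average remains large, apply Lemma~\ref{pet} with $y=t_4$, and use the pigeonhole principle in $w$. Either way, $\lim\E_{z,t,h}\|\Delta_hF_l\|_{w_1,\dots,w_s}>0$ for some $w_1,\dots,w_s$, so $F_l$ is not uniform. This proves the claim, and therefore
\begin{equation}\label{indep}
\mathbf E\prod_j\tau_{\gamma_j}F_j=\prod_j\mathbf E\,\tau_{\gamma_j}F_j.
\end{equation}

The functions $f_{i,z}(x)$ define elements $f_i\in\mathcal A_0$, which are fixed by $\Sigma$. Let $\nu$ be the conditional law of $(\tau_\kappa(f_0,\dots,f_k))_{\kappa\in\Gamma}$ given the dual functions. It is a process, and it satisfies (i) and (ii) by~\eqref{indep}. One of the $f_i$ is uniform, so Proposition~\ref{abstract} gives $\mathbf E\prod_i\tau_{r_i(t_1)}f_i=0$. Thus this product is uniform, which implies that
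\[
\lim\E_{z,y}\Big|\E_x\prod_{i=0}^kf_{i,z}(x+r_i(y))\Big|=0.
\]
This contradicts the hypothesis.
\end{proof}

\section{Grids and phases}\label{grids}
For the rest of the paper, $r_0,\dots,r_k$ are as in Proposition~\ref{abstract}, and $d$ bounds their degrees. A process satisfying (i) and (ii) is called \textit{admissible}. The two lemmas in this section are versions of the square locality and the exact lines obtained in~\cite[Sections 3 and 4]{O} for a single transformation. The first rests on Austin's method of sated extensions~\cite{A}. Since our setting is different, we prove both in full.

Call $y\in K$ a \textit{direction} if $y=\sigma t_1$ for an automorphism $\sigma\in\Sigma$. Call $y,y'$ \textit{transverse} if $(y,y')=(\sigma t_1,\sigma t_2)$ for such a $\sigma$. For any two directions $y,y'$, the directions $y$ and $\pi^ny'$ are transverse once $n$ is large.

A \textit{line} with direction $y$ is a family of sites $(\kappa+r_j(y))_{0\leq j\leq k}$, and $j$ is the \textit{position} of a site on it. A \textit{grid} is an array $X_{ij}:=X_{\kappa+r_i(y')+r_j(y)}$ with $y,y'$ transverse. Two lines with transverse directions through a common site form a row and a column of a grid. By (i), almost surely any $k$ rows of a grid are independent, and so are any $k$ columns.

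\subsection{Sated processes}
A process $\nu'$ on $(\mathcal X')^\Gamma$ \textit{extends} $\nu$ if its image under some continuous map $\mathcal X'\to\mathcal X$, applied at every site, has the same distribution as $\nu$. It suffices to prove Proposition~\ref{abstract} for an extension.

\begin{lemma}\label{sated}
Every admissible process has an admissible extension in which, almost surely, every grid has the following property.
\begin{enumerate}
\item[(G)] For all proper subsets $I,J$ of $\{0,\dots,k\}$, the rows in $I$ and the columns in $J$ are conditionally independent given the entries in $I\times J$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal W$ be the countable family of finite unions of single sites and images of affine maps. For $F\in C(\mathcal X^\Gamma)$, $W\in\mathcal W$, and an extension $\nu'$ with coordinates $X'$, consider the energy
\[
\E\,\|\E_{\nu'}(F(X)\,|\,X'_W)\|_{L^2(\nu')}^2.
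\]
It is bounded, and does not decrease under further extension. Build a tower of admissible extensions whose $n$th step brings one energy within $1/n$ of its supremum over all admissible extensions of the current stage. Arrange that each pair $(F,W)$, with $F$ in a countable dense set of functions from any stage, is treated infinitely often. The inverse limit is an admissible process, since the defining conditions can be tested on functions from finite stages. Rename it $\nu$. No admissible extension $\nu'$ increases any energy, so, almost surely under $\nu'$,
\begin{equation}\label{sat}
X_\Gamma\perp X'_W\mid X_W\qquad(W\in\mathcal W).
\end{equation}

Put $Y^j_\kappa:=X_{r_j(t_1)+\pi\kappa}$ and $Y_\kappa:=(Y^0_\kappa,\dots,Y^k_\kappa)$, and write $Y^J:=(Y^j)_{j\in J}$. We show by induction on $|J|\leq k$ that, almost surely under $\nu$,
\begin{equation}\label{local}
Y^J_\Gamma\perp Y_W\mid Y^J_W\qquad(W\in\mathcal W).
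\end{equation}
Taking $W=\{r_i(t_1):i\in I\}$ then gives (G) for one grid, and hence for all.

The case $J=\emptyset$ is trivial. Assume~\eqref{local} for some $J$ with $|J|<k$, and let $j\notin J$. Let $\nu'$ be the conditional law of $Y_\Gamma$ given $Y^J_\Gamma$ under $\nu$. This is a random measure, determined by $\nu$ and $Y^J_\Gamma$. We check that it is an admissible extension of $\nu$.

Let $\phi\kappa=\sigma\kappa+\kappa_0$. There is a $\sigma^+\in\Sigma$ with $\sigma^+t_1=t_1$ and $\sigma^+\pi=\pi\sigma$. Reindexing $X$ by $\kappa\mapsto\sigma^+\kappa+\pi\kappa_0$ reindexes $Y$ by $\phi$. By~\eqref{local} with $W=\phi\Gamma$, the measure $\phi^*\nu'$ is therefore obtained from the reindexed $X$ exactly as $\nu'$ is obtained from $X$. So $\nu'$ is a process.

Next, let $(\gamma_l)$ be $m$-free for $\nu$, and put $W_l:=\gamma_l+\pi^m\Gamma$. Then $Y_{W_l}$ is a function of $X_{\rho W_l}$, where $\rho$ is the cycle $t_1\mapsto t_2\mapsto\dots\mapsto t_{m+1}\mapsto t_1$. So the $Y_{W_l}$ are independent under $\nu$. They remain independent given the $Y^J_{W_l}$, and hence under $\nu'$, by~\eqref{local} with $W=\bigcup_lW_l$. Thus $\nu'$ is admissible.

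Finally, $Y^j_\Gamma$ is independent of $Y^J_\Gamma$ by (i), so $\nu'$ extends $\nu$ through the $j$th coordinate. Now~\eqref{sat} says that $Y^j_\Gamma\perp Y_W\mid(Y^j_W,Y^J_\Gamma)$. Also~\eqref{local} implies that $Y^J_\Gamma\perp Y_W\mid(Y^j_W,Y^J_W)$. Together these give~\eqref{local} for $J\cup\{j\}$.
\end{proof}

\subsection{Phases}
From now on $\nu$ is as in Lemma~\ref{sated}, and expectations are with respect to a typical value of $\nu$. Suppose that $\chi_0,\dots,\chi_k$ are functions of modulus one, one at each site of a line $\ell$, whose product is constant. We then call each $\chi_i$ a \textit{phase} of $\ell$. Phases that differ by a constant factor are identified.

Since any $k$ sites of $\ell$ are independent, each $\chi_i$ determines the others, and $|\E\chi_i|=\prod_{j\neq i}|\E\chi_j|$. As $k\geq2$, the $\chi_i$ are either all constant or all of mean zero. The phases of $\ell$ at a given site form a group, so distinct ones are orthogonal.

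Let $\kappa$ be a site of $\ell$. On the space $L^2_0(X_\kappa)$ of mean zero functions, define
\[
Q_\ell f:=\E\big(\E(f\,|\,\text{the other sites of }\ell)\,\big|\,X_\kappa\big),\qquad C_\ell:=(\ker Q_\ell)^\perp.
\]
The sites of $\ell$ are independent exactly when $C_\ell=0$.

\begin{lemma}\label{phases}
Almost surely, the following hold for all lines and all of their sites.
\begin{enumerate}
\item The nonconstant phases of $\ell$ at $\kappa$ form an orthonormal basis of $C_\ell$.
\item Let $\ell$ and $\ell'$ be a row and a column of a grid that meet at $\kappa$, and let $\chi$ be a phase of $\ell$ at $\kappa$. Then either $\chi\perp C_{\ell'}$, or $\chi$ belongs to an array of functions $\chi_{ij}(X_{ij})$ of modulus one whose product along every row and every column is constant.
\end{enumerate}
In particular, two phases at the same site that belong to transverse lines are equal or orthogonal.
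\end{lemma}
\begin{proof}
The properties of a grid that we use are unchanged by transposing it or permuting its rows or columns. So we take $\ell$ to be row $0$ and $\ell'$ to be column $0$.

\textit{Step 1: commuting projections.} On the mean zero $L^2$ functions $g_i$ of the rows, define the bounded multilinear form $T(g_0,\dots,g_k):=\E g_0\cdots g_k$. Let $N:=\{g_0:T(g_0,\cdot)=0\}$. Say that an operator $A$ \textit{moves to slot $i$} if applying $A$ to $g_0$ has the same effect on $T$ as applying some fixed operator to $g_i$. Such an operator preserves $N$. Operators in different slots commute, so
\begin{equation}\label{move}
\text{if $A$ moves to slot $1$ and $B$ to slot $2$, then $AB-BA$ has range in $N$.}
\end{equation}

In each row, let $P$ be the conditional expectation on the entry in column $0$, and let $P'$ be the conditional expectation on the other entries. By (G) and the independence of any $k$ rows, applying $P$ in any one slot of $T$ has the same effect as applying it in all slots. The same is true of $P'$. By~\eqref{move}, the self-adjoint operators $P$ and $P'$ preserve $N^\perp$ and commute there. Also $PN=\ker Q_{\ell'}$, so $PN^\perp=C_{\ell'}$. Hence
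\begin{equation}\label{stay}
P'C_{\ell'}\subset C_{\ell'}.
\end{equation}
Moreover, let $Q_i=PP'$ be the operator of row $i$ at $X_{i0}$. For $f_i\in L_0^2(X_{i0})$, we have
\begin{equation}\label{slide}
T(Q_0f_0,f_1,\dots,f_k)=T(f_0,Q_1f_1,\dots,Q_kf_k).
\end{equation}

\textit{Step 2: $Q_\ell$ is a projection.} We may take $\kappa=0$. The map $\pi^*$ preserves the distribution of $\nu$ and does not change the law of $X_0$. Apply the Poincar\'e recurrence theorem to the events $\|Q_\ell(g-\E g)-g'\|_{L^2}<1/m$, where $g,g'$ lie in a countable dense subset of $C(\mathcal X)$. It shows that, almost surely and for every $n_0$, the space $C_\ell$ lies in the closed span of the $C_{\pi^n\ell}$ with $n\geq n_0$. These lines are transverse to $\ell$ when $n_0$ is large.

Let $f\in C_\ell$. By~\eqref{stay}, the function $P'f$ depends only on $X_\kappa$, so $P'f=Q_\ell f\in C_\ell$. Then $f-P'f$ lies in both $C_\ell$ and $\ker Q_\ell$, so $f=P'f$. Thus $Q_\ell$ is the orthogonal projection onto $C_\ell$, and $C_\ell$ consists of the elements of $L^2_0(X_\kappa)$ that are also functions of the other sites of $\ell$. By~\eqref{stay}, the projections $Q_\ell$ and $Q_{\ell'}$ commute. It follows that $C_\ell$ is the closed span of the spaces $C_\ell\cap C_{\ell'}$ with $\ell'$ transverse to $\ell$.

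\textit{Step 3: $C_\ell\cap C_{\ell'}$ is spanned by phases of $\ell$.} This is a measurable form of Toyoda's theorem on medial quasigroups~\cite{T}. Let $\tilde X_{ij}$ generate the events that are determined by $X_{ij}$, by the rest of its row, and also by the rest of its column. Then $L^2_0(\tilde X_{00})=C_\ell\cap C_{\ell'}$. By~\eqref{slide} and Step 2, each $\tilde X_{ij}$ is a function of the other entries of $\tilde X$ in its column, and likewise in its row. Let $T_j$ be the restriction of $T$ to $\prod_iL^2_0(\tilde X_{ij})$. Then $T_0$ has trivial kernel in slot $0$. By the argument for~\eqref{move}, the unitary operators on $L^2_0(\tilde X_{00})$ that move, together with their inverses, to both slots $1$ and $2$ of $T_0$ form an abelian group $G$.

Fix $b\geq1$, and put $z_i:=(\tilde X_{ij})_{j\neq0,b}$. The tuple $(z_0,\dots,z_k)$ is independent of column $0$, and is also independent of column $b$. Given $z_i$, the variables $\tilde X_{i0}$ and $\tilde X_{ib}$ determine each other. This defines unitary operators $U_{i,z_i}:L^2_0(\tilde X_{i0})\to L^2_0(\tilde X_{ib})$ such that, almost surely,
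\[
T_0(f_0,\dots,f_k)=T_b(U_{0,z_0}f_0,\dots,U_{k,z_k}f_k).
\]
For $i\in\{1,2\}$, compare this with the identity obtained by resampling $(z_0,z_i)$ conditionally on the other $z_l$. Since $z_0$ is independent of those $z_l$, we find that $U_{0,z'}^{-1}U_{0,z}\in G$ for almost every independent pair $z,z'$.

For bounded $g$, put $A_g:=\E\,g(z_0)U_{0,z_0}$, so that $A_gf=\E(g(z_0)f\,|\,\tilde X_{0b})$. As $\tilde X_{00}$ and $\tilde X_{0b}$ are independent, $A_g$ has a bounded kernel and is compact. The operators $A_{g'}^*A_g$, for all $b$, $g$, and $g'$, lie in the abelian von Neumann algebra generated by $G$. They therefore have a common orthonormal eigenbasis.

Let $\chi$ belong to this basis. Varying $g$ and $g'$ shows that $U_{0,z}\chi$ and $U_{0,z'}\chi$ are almost surely proportional. In other words, $\chi$ is a function of $\tilde X_{0b}$ times a function of $z_0$. This holds for every $b$, so $\chi=\chi_1(X_{01})\cdots\chi_k(X_{0k})$. Now $\E(|\chi|^2\,|\,X_{0b})$ is constant and is proportional to $|\chi_b|^2$. So each $\chi_b$ has constant modulus, and $\chi$ is a phase. With Step 2, this proves (1).

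\textit{Step 4: proof of (2).} Let $\chi=\chi_1(X_{01})\cdots\chi_k(X_{0k})$ be a nonconstant phase of $\ell$. By~\eqref{slide} and (1),
\[
Q_{\ell'}\chi=\sum_\xi c(\xi)\,\xi_1\cdots\xi_k=\sum_\xi c(\xi)\prod_{j=1}^k(\xi_{1j}\cdots\xi_{kj}),
\]
where $\xi_i=\xi_{i1}(X_{i1})\cdots\xi_{ik}(X_{ik})$ runs over the nonconstant phases of row $i$ at $X_{i0}$. On the other hand, (G) gives
\[
Q_{\ell'}\chi=\E(\chi\,|\,\text{rows }1,\dots,k)=\prod_{j=1}^k\E(\chi_j\,|\,X_{1j},\dots,X_{kj}).
\]
For each $j$, the functions $\xi_{1j}\cdots\xi_{kj}$ are orthonormal as $\xi$ varies. Since $k\geq2$, the sum can factor over the columns only if at most one $c(\xi)$ is nonzero.

Thus $Q_{\ell'}\chi$ is either zero or a nonzero multiple of a phase $\chi'=\xi_1\cdots\xi_k$ of $\ell'$. In the latter case $\chi'=Q_\ell\chi'$, because the projections commute. The transposed argument then shows that $\chi'$ is a phase of $\ell$. It is not orthogonal to $\chi$, so it is $\chi$. By the independence of columns $1,\dots,k$, each $\chi_j$ is proportional to $\xi_{1j}\cdots\xi_{kj}$. The functions $\chi$, $\overline{\chi_j}$, $\overline{\xi_i}$, and $\xi_{ij}$ form the required array.
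\end{proof}

\section{Proof of Proposition~\ref{abstract}}\label{final}
\subsection{Transporting phases}
Let $\mathcal U$ be the group of functions of modulus one on $(\mathcal X^\Gamma,\nu)$ modulo constants, written additively. Let $\mathcal U_\kappa$ be the subgroup of functions of $X_\kappa$. Suppose that $\chi\in\mathcal U_\kappa$ is a phase of the line with direction $y$ on which $\kappa$ has position $i$. We then say that $\chi$ \textit{admits} $(y,i)$, and write $\theta^y_{ij}\chi$ for the corresponding phase in position $j$. The $\theta_{ij}^y$ are partially defined homomorphisms, $\theta^y_{ji}$ is the inverse of $\theta^y_{ij}$, and
\begin{equation}\label{relation}
\sum_{j=0}^k\theta^y_{ij}\chi=0\quad\text{in }\mathcal U.
\end{equation}
Lemma~\ref{phases}(2) has the following consequence.
\begin{enumerate}
\item[(T)] Let $y,y'$ be transverse, and let $\chi$ admit $(y,i)$. Then $\chi$ admits $(y',i')$ if and only if $\theta^y_{ij}\chi$ does, and in that case $\theta^{y'}_{i'j'}\theta^y_{ij}\chi=\theta^y_{ij}\theta^{y'}_{i'j'}\chi$.
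\end{enumerate}
A \textit{loop} is a composition of maps $\theta^y_{ij}$ that returns to its starting site.

\begin{lemma}\label{recur}
The following holds almost surely. Let $\chi_1,\dots,\chi_m\in\mathcal U_\kappa$ be phases. Consider a finite list of true statements, each of the form ``$\chi_a$ admits $(y,i)$'', ``$\chi_a$ does not admit $(y,i)$'', or ``the loop $u$ takes $\chi_a$ to $\chi_b$''. Then, for infinitely many $n$, the statements all remain true when every direction $y$ in them is replaced by $\pi^ny$.
\end{lemma}
\begin{proof}
We may take $\kappa=0$, and assume that the list says of each $\chi_a$ that it admits some pair. Choose $g_a$ from a fixed countable dense subset of $C(\mathcal X)$ with $\|\chi_a-g_a\|_{L^2}<1/4$. Consider the event that the list is satisfied by some functions $\chi_a'$ of $X_0$, of modulus one, with $\|\chi_a'-g_a\|_{L^2}<1/4$. Being a phase of a given line is a Borel condition, as it means being an $L^2$ limit of products of continuous functions of the other sites. So the event is analytic, and hence measurable.

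There are countably many such events. By Poincar\'e recurrence, each one that contains $\nu$ almost surely contains $(\pi^n)^*\nu$ for infinitely many $n$. For large $n$ of this kind, $\chi_a$ and the new witness $\chi_a'$ are phases of transverse lines at distance less than $1/2$. By Lemma~\ref{phases}, they are equal in $\mathcal U$.
\end{proof}

We will use the directions
\[
y_n:=\frac{t_1+\alpha t_3+\mu t_4}{t_2+\beta t_3},\qquad n=(\alpha,\beta,\mu)\in\kk^3.
\]
They are permuted transitively by the linear substitutions $t_1\mapsto t_1+\alpha t_3+\mu t_4$, $t_2\mapsto t_2+\beta t_3$, which form an action of $\kk^3$. Any two of them are transverse. Indeed, for $n\neq0$, the field $\kk(t_1,\dots,t_4)$ is generated by $y_0,y_n,t_2,t_3$ if $\mu\neq0$, and by $y_0,y_n,t_2,t_4$ if $\mu=0$.

Property (T) says nothing about two steps in the same direction. The next lemma deals with these.

\begin{lemma}\label{flat}
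Every finite $\cN\subset\kk^3$ lies in a finite $\cN''\subset\kk^3$ for which the following holds almost surely. Let $\cB_\kappa$ be the group of those $\chi\in\mathcal U_\kappa$ that admit $(y_n,0)$ for all $n\in\cN''$. Then the maps $\theta^{y_n}_{0j}$, for $n\in\cN$ and $1\leq j\leq k$, are commuting automorphisms of $\bigoplus_\kappa\cB_\kappa$.
\end{lemma}
\begin{proof}
The polynomial part of $r_j$, evaluated at $y_n$, is killed by $d+1$ differences of $n$ along multiples of $(1,0,0)$. Its polar part at $b\in\kk$ is killed by $d+1$ differences along multiples of $(b,1,0)$. So there are $u_1,\dots,u_J\in\kk^3$ such that
\begin{equation}\label{cube}
\sum_{\omega\in\{0,1\}^J}(-1)^{|\omega|}r_j(y_{n+\omega\cdot u})=0\qquad\text{for all $n$ and $j$}.
\end{equation}
Choosing the multiples successively, we obtain two such tuples $u,u'$ for which the sums $\omega\cdot u+\omega'\cdot u'$ are all distinct. Let $\mathcal Q$ be the set of these sums, and put $\cN':=\cN+\mathcal Q$ and $\cN'':=\cN'+\mathcal Q$.

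Let $n\in\cN'$, $y:=y_n$, and $\chi\in\cB_\kappa$. Apply to $\chi$ the maps $\theta_{0j}^{y_{n+\omega\cdot u}}$ with $|\omega|$ even to get $\chi_+$, and those with $|\omega|$ odd to get $\chi_-$. Both are defined by (T), and they lie at the same site by~\eqref{cube}. By (T), they admit the same pairs $(\pi^ly,i)$ for all large $l$. By Lemma~\ref{recur}, they therefore admit the same pairs $(y,i)$. Now $\chi_+$ admits $(y,j)$ and $\chi_-$ admits $(y,0)$, so each admits both. Undoing the steps with $\omega\neq0$, we find that $\chi$ admits $(y,j)$ and that $\theta^y_{0j}\chi$ admits $(y,0)$. Together with (T), this shows that $\theta^y_{0j}$ maps $\cB_\kappa$ bijectively onto $\cB_{\kappa+r_j(y)}$ for every $\kappa$.

Next, any two loops $v,w$ formed from these bijections and their inverses commute. Indeed, let $\chi\in\cB_\kappa$. Lemma~\ref{recur} provides a loop $\tilde v$ that agrees with $v$ on $\chi$ and on $w\chi$, and whose directions are transverse to those of $w$. By (T), we have $vw\chi=\tilde vw\chi=w\tilde v\chi=wv\chi$.

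By (T), it remains to show that $A:=\theta^{y_n}_{0i}$ and $B:=\theta^{y_n}_{0j}$ commute for $n\in\cN$. By~\eqref{cube}, there are loops $AA'$ and $BB'$, where $A'$ uses only the directions $y_{n+\omega\cdot u}$ and $B'$ only the directions $y_{n+\omega\cdot u'}$, with $\omega\neq0$. By (T), the maps $A'$ and $B'$ commute with each other and with $A$ and $B$. Since $AA'$ and $BB'$ commute, so do $A$ and $B$.
\end{proof}

\subsection{Eliminating the finite poles}
We write $[\gamma]$ for the element of a group ring that corresponds to $\gamma$. The set $\cN$ below has small projections in several directions and a large projection in one more, as in the sums-differences problem of Katz and Tao~\cite{KT}.

\begin{lemma}\label{algebra}
There is a finite $\cN\subset\kk^3$ with the following property. Let $\Gamma_0$ be the group generated by the $r_i(y_n)$ with $n\in\cN$. For every field $C$ and all $c_{i,n}\in C^\times$, the ideal of $C[\Gamma_0]$ generated by the elements
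\[
e_n:=\sum_{i=0}^kc_{i,n}[r_i(y_n)],\qquad n\in\cN,
\]
contains a nonzero element supported in a single coset of $\Pi$.
\end{lemma}
\begin{proof}
Write $r_i=P_i+S_i$, where $P_i$ is a polynomial with $P_i(0)=0$ and $S_i$ is regular at $\infty$. Then $P_0=0$, and $P_i\neq0$ for $i\geq1$. Let $b_1,\dots,b_m\in\kk$, with $m\geq1$, include all of the finite poles. Put $L:=d(k+1)^2$, and let $M$ be a large integer. For an integer $\beta=\sum_{l=1}^ma_lM^{l-1}$ with digits $0\leq a_l<M$, put $\alpha(\beta):=\sum_lb_la_lM^{l-1}$. Define
\[
\cN:=\{(\alpha(\beta),\beta,\mu):\beta,\mu\in\Z,\ 0\leq\beta<M^m,\ 0\leq\mu\leq L\},
\]
and write $y_{\beta,\mu}$ for the corresponding directions.

The polar part of $r_i$ at $b_l$, evaluated at $y_{\beta,\mu}$, is a fixed polynomial of degree at most $d$ in
\[
\frac{t_2+\beta t_3}{t_1-b_lt_2+(\alpha(\beta)-b_l\beta)t_3+\mu t_4}.
\]
The number $\alpha(\beta)-b_l\beta$ does not depend on the digit $a_l$, so at most $(L+1)M^{m-1}$ denominators occur. For each denominator, the values are given by a polynomial of degree at most $d$ in the integer $\beta$, and so generate a group of rank at most $d+1$. Hence the group $\Gamma'$ generated by all of the $S_i(y_{\beta,\mu})$ has rank $O(M^{m-1})$. Fix $M$ so that this rank is less than $M^m$.

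For a given $\beta$, put $z:=y_{\beta,0}$ and $w:=t_2+\beta t_3$. By Taylor's formula,
\[
P_i(y_{\beta,\mu})=P_i(z)+\sum_{e=1}^d\mu^e\gamma_{i,e},\qquad\gamma_{i,e}:=\frac{P_i^{(e)}(z)\,t_4^e}{e!\,w^e}\in\Pi.
\]
Let $\Theta_\beta$ be the group generated by the $\gamma_{i,e}$. Every nonzero element of $\Theta_\beta$ has a positive power of $w$ as its reduced denominator. So the sum $\Theta:=\sum_\beta\Theta_\beta$ is direct.

Let $\Gamma_1:=\Gamma_0+\Gamma'+\Theta$, and let $\mathfrak q$ be a prime ideal of $C[\Gamma_1]$ that contains the $e_n$. Let $\mathbb L$ be the fraction field of the quotient, and let $E:\Gamma_1\to\mathbb L^\times$ be the natural homomorphism. Let $\mathbb L'$ be the subfield generated by $C$ and $E(\Gamma')$.

We claim that, for each $\beta$, the image under $E$ of a basis of $\Theta_\beta$ is algebraically dependent over $\mathbb L'$. If not, there is a real valuation $v$ of $\mathbb L$ that is trivial on $\mathbb L'$ and for which $v\circ E$ is injective on $\Theta_\beta$. When $P_i\neq P_j$ we have $\gamma_{i,1}\neq\gamma_{j,1}$, so
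\[
v(E(P_i(y_{\beta,\mu})))-v(E(P_j(y_{\beta,\mu})))
\]
is a nonconstant polynomial in $\mu$ of degree at most $d$. Choose $\mu\in\{0,\dots,L\}$ at which none of these polynomials vanishes. Collecting the terms of the corresponding $e_n$ that have the same $P_i$ gives
\[
\sum_Pa_PE(P(y_{\beta,\mu}))=0,\qquad a_P\in\mathbb L'.
\]
The coefficient of the zero polynomial is $c_{0,n}\neq0$, and the nonzero terms have distinct valuations. This is impossible, and the claim follows.

The transcendence degree of $C(E(\Theta))$ over $C$ is therefore at most
\[
\operatorname{rank}\Gamma'+\sum_\beta(\operatorname{rank}\Theta_\beta-1)<\operatorname{rank}\Theta.
\]
So $\mathfrak q$ contains a nonzero element of the domain $C[\Theta]$. Multiply such elements over the finitely many minimal primes containing the $e_n$, and take a high power. This gives a nonzero element of $C[\Theta]$ in the ideal of $C[\Gamma_1]$ generated by the $e_n$. Restrict it to a coset of $\Gamma_0$ that meets its support, and translate the result into $\Gamma_0$.
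\end{proof}

\begin{proof}[Proof of Proposition~\ref{abstract}]
Let $\nu$ be as in Lemma~\ref{sated}, and suppose that the conclusion fails. By Lemma~\ref{phases}, there is a $g\in C(\mathcal X)$ such that, with positive probability, some nonconstant phase at the site $0$ admits $(y_0,0)$ and lies within $1/4$ of $g$ in $L^2$.

Take $\cN$ from Lemma~\ref{algebra} and $\cN''$ from Lemma~\ref{flat}. The theorem of Furstenberg and Katznelson~\cite{FuK} states that if $T_1,\dots,T_m$ are commuting probability-preserving maps and $B$ has positive measure, then so does $\bigcap_jT_j^{-l}B$ for some $l\geq1$. Apply it to the action of $\kk^3$ that permutes the $y_n$. With positive probability, there is such a phase for each of the directions $y_{ln}$, $n\in\cN''$. After rescaling $t_3$ and $t_4$, we may assume that $l=1$. These phases belong to transverse lines and are not orthogonal, so they coincide. We may therefore fix a typical $\nu$ for which $\cB_0\neq0$.

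By Lemma~\ref{flat}, the group $\bigoplus_\kappa\cB_\kappa$ is a module over the ring $A$ of integer Laurent polynomials in variables $\theta_{n,j}$, for $n\in\cN$ and $1\leq j\leq k$, which act as $\theta^{y_n}_{0j}$. Grade $A$ by giving $\theta_{n,j}$ the degree $r_j(y_n)$. Since $\Gamma_0$ is free abelian, we can write $A=A_0[\Gamma_0]$, where $A_0$ is the Noetherian ring of elements of degree zero. Each $\theta_{n,j}$ is then a unit of $A_0$ times $[r_j(y_n)]$. Put $e_n:=1+\sum_j\theta_{n,j}$. By~\eqref{relation}, the summation map $\bigoplus_\kappa\cB_\kappa\to\mathcal U$ vanishes on the image of each $e_n$.

The nonzero $A_0$-module $\cB_0$ has an associated prime, so some $\chi\in\cB_0$ has a prime annihilator $\mathfrak p\subset A_0$. Apply Lemma~\ref{algebra} to the fraction field of $A_0/\mathfrak p$, clear denominators, and lift to $A$. We obtain an element $\sum_\gamma a_\gamma[\gamma]$ of the ideal generated by the $e_n$ such that the set $S:=\{\gamma:a_\gamma\notin\mathfrak p\}$ is nonempty and lies in one coset of $\Pi$. Applying this element to $\chi$ gives
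\[
\sum_{\gamma\in S}[\gamma]a_\gamma\chi=0\quad\text{in }\mathcal U,
\]
where each term $[\gamma]a_\gamma\chi$ is a nonzero element of $\mathcal U_\gamma$. Thus a product of nonconstant functions of modulus one of the variables $X_\gamma$, $\gamma\in S$, is constant. But these variables are independent by (ii), which is a contradiction.
\end{proof}

\end{document}
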